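\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Number of Haar Distributed Eigenvectors\\ of the Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n\times n$ real symmetric Wigner matrices whose entries have a Gaussian component of arbitrarily small fixed variance. Let $p\ge3$ be the order of the first non-zero higher cumulant of the entries. We show first that no rotation equivariant observation of the matrix carrying at most $n^{2-2/p-\eps}$ bits can detect the lack of orthogonal invariance. Then we find how many eigenvectors are jointly Haar distributed. Any $k\le n^{1-2/p-\eps}$ eigenvectors, with all their $nk$ coordinates, are close in total variation to a Haar frame independent of the spectrum. For $k\ge n^{1-2/p+\eps}$, the law of a typical family of $k$ eigenvectors is asymptotically singular to the Haar measure.
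\end{abstract}

\section{Introduction}

The matrix of eigenvectors of the Gaussian Orthogonal Ensemble (GOE) is Haar distributed and independent of the eigenvalues. A general $n\times n$ Wigner matrix $M$ has no rotational symmetry, and a basic question of the theory is how much of this picture survives. In many respects it does. Finitely many coordinates of finitely many eigenvectors are asymptotically Gaussian (see \cite{KY,TV,BY,MY}, and \cite{BL} for quantitative results). Quantum unique ergodicity holds with the optimal rate and with Gaussian fluctuations \cite{CES1,CES2}, and the largest coordinate obeys the Gumbel law \cite{Os}. Each of these results concerns particular functionals of the eigenvectors.

There are also results in the opposite direction. Lytova \cite{Ly} found the limiting law of
\begin{equation}\label{xi}
\xi^A[\varphi]=\Tr\varphi(M)A
\end{equation}
for smooth $\varphi$ and non-random $A$, and showed that it may contain all cumulants of the entries of $M$ (see also \cite{PRS} for matrix elements). Likewise, the Brownian bridge limits for partial sums of squared coordinates \cite{BG,BPZ} are obtained under moment matching conditions. Thus a macroscopic part of the eigenbasis remembers the law of the entries. As stressed in \cite{Ly}, the eigenvectors of non-Gaussian matrices share some asymptotic properties with the Haar frame, but not all of them.

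\medskip

In this paper we locate the boundary between these two behaviors. We ask for which $k$ the law of $k$ entire eigenvectors is close to the Haar measure in total variation, that is, with respect to all tests at once. Let $p\ge3$ be the order of the first non-zero cumulant of the entries beyond the variance. Our main result, Theorem \ref{t:main}, says that the transition occurs at
\begin{equation}\label{thr}
k=n^{1-2/p+o(1)}.
\end{equation}
Below this threshold every family of $k$ eigenvectors, in the bulk or at the edge, is asymptotically Haar distributed and independent of the spectrum. Above it, a typical family allows one to estimate the $p$th moment of the entries. Here are some cases.

\textit{1. Non-zero third moment.} The threshold is $n^{1/3}$.

\textit{2. Symmetric entries with non-zero fourth cumulant.} The threshold is $n^{1/2}$.

\textit{3. Four moments matching those of the GOE.} The threshold is at least $n^{3/5}$. It stays polynomially below $n$ unless the entries are Gaussian.

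\medskip

\noindent The positive part follows from Theorem \ref{t:obs}, which is not specific to eigenvectors. It states that any equivariant observation of $M$ with at most $n^{2-2/p-\eps}$ bits has an asymptotically rotation invariant law. In particular, this many statistics (\ref{xi}), taken in a typical basis, behave jointly as if the eigenvectors were Haar distributed.

Some smoothness is necessary for such statements, since for discrete entries the law of an eigenvector is atomic. We assume that the entries are Gaussian divisible, as in \cite{Jo}, with an arbitrarily small fixed Gaussian component. We do not treat general smooth densities or the window $n^{o(1)}$ in (\ref{thr}).

The proof starts from the interpolation and the differentiation formula of \cite{KKP,LP,Ly}. The main new step is a bound for the resulting derivatives which uses only the symmetry and the size of the observation. It combines sign changes in the eigenbasis with a Gaussian version of the level-$k$ inequalities (see \cite{OD}) and with matrix chaos inequalities. We also use a partial diagonalization conditionally on the non-Gaussian part of the matrix, a device familiar from the non-Hermitian theory \cite{MO}. Thresholds of a similar nature are known in the high-dimensional CLT for Wishart matrices \cite{BuG}.

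The paper is organized as follows. Section \ref{s:def} collects definitions and known facts. Section \ref{s:GOE} contains the estimates for Gaussian perturbations of a fixed matrix. We treat general observations of Wigner matrices in Section \ref{s:obs} and eigenvectors in Section \ref{s:main}. An auxiliary lemma on finitely many eigenvectors is proved in Section \ref{s:aux}, independently of Sections \ref{s:GOE}--\ref{s:main}. Only real symmetric matrices are considered.

\textit{Convention}: $C$ and $c$ denote positive constants independent of $n$, which may change from line to line. We write $\|\cdot\|$ for the Euclidean or the operator norm, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, and $\|\cdot\|_m$ for the $L^m$ norm of a random variable.

\section{Definitions and Technical Means}\label{s:def}

Let $\{w_{ij}\}_{i\le j}$ be i.i.d.\ real random variables with mean $0$, variance $1$ and finite moments $\mu_q$ of all orders. The Wigner matrix is
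\begin{equation}\label{W}
M=n^{-1/2}W,\qquad W_{ij}=W_{ji}=(1+\delta_{ij})^{1/2}w_{ij},\quad 1\le i\le j\le n.
\end{equation}
Gaussian $w_{ij}$ give the GOE, denoted by $\widehat M=n^{-1/2}\widehat W$. We call $W$ \emph{Gaussian divisible} if
\begin{equation}\label{div}
W=\sqrt{1-t}\,W'+\sqrt t\,\widehat W
\end{equation}
for some fixed $t\in(0,1)$, where $W'$ is of the form (\ref{W}) and is independent of $\widehat W$. Let $\kappa_q$ be the cumulants of $w_{ij}$. For non-Gaussian entries we put
\begin{equation}\label{p}
p=\min\{q\ge3:\ \kappa_q\ne0\}.
\end{equation}

Let $\Lambda=(\lambda_1\le\dots\le\lambda_n)$ be the eigenvalues of $M$, and let $u_1,\dots,u_n$ be the orthonormal eigenvectors, taken with independent uniform signs. For $S\subset\{1,\dots,n\}$ with $|S|=k$, the matrix $U_S=(u_a)_{a\in S}$ belongs to the manifold $\mathbb V_k$ of orthonormal $k$-frames. We denote by $\pi_k$ the Haar probability measure on $\mathbb V_k$ and by $dR$ that on $O(n)$. The law of a random element is denoted by $\mathcal L(\cdot)$ and the total variation distance by $d_{TV}\in[0,1]$.

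\begin{definition}\label{d:obs}
Let $O(n)$ act measurably on a standard Borel space $\mathcal X$, preserving a probability measure $\pi$. An \emph{observation of size $d$} is a measurable family of probability densities $\rho(x|W)$ with respect to $\pi$, indexed by the real symmetric matrices $W$, such that
\[
\rho(Rx|RWR^T)=\rho(x|W)\quad(R\in O(n)),\qquad \rho(x|W)\le e^d .
\]
Its \emph{outcome} is a random element $x$ with the law $\rho(x|W)\pi(dx)$, given $W$.
\end{definition}

We write $X\prec Y$ if $\Pb\{|X|>n^\eps Y\}\le n^{-D}$ for all fixed $\eps,D>0$ and large $n$, uniformly in the indices involved. Such estimates are also uniform over the entry laws with given bounds on the moments.

Let $\rho_{sc}$ be the semicircle density on $[-2,2]$, $m_{sc}$ its Stieltjes transform, and $\gamma_a$ its $a/n$-quantile. The next proposition contains the local semicircle law with rigidity \cite{EYY,BK}, and the equipartition principle \cite{BES} in its real symmetric version.

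\begin{proposition}\label{p:wig}
(i) For the Wigner matrix (\ref{W}) and any fixed $\eps>0$ we have, uniformly in $|\Re z|\le5$ and $n^{-1+\eps}\le\Im z\le5$,
\[
(M-z)^{-1}_{ij}-\delta_{ij}m_{sc}(z)\prec(n\Im z)^{-1/2},\qquad
\lambda_a-\gamma_a\prec n^{-2/3}\min(a,n+1-a)^{-1/3}.
\]
(ii) If (\ref{div}) holds and $H=\sqrt{1-t}\,n^{-1/2}W'$, then for all $a,b$
\begin{equation}\label{equi}
(Hu_a,u_b)-(1-t)\lambda_a\delta_{ab}\prec n^{-1/2}.
\end{equation}
\end{proposition}

We need two consequences of (i). Put $\Delta_{ij}=e_ie_j^T+e_je_i^T$. By the resolvent identity, the entries of the resolvent remain bounded when $W$ is replaced by $W+w\Delta_{ij}$ with $|w|\le n^{1/3}$. Hence
\begin{equation}\label{deloc}
\max_l|u(l)|\prec n^{-1/2}
\end{equation}
simultaneously for all unit eigenvectors $u$ of all these matrices. Next, by the Cauchy formula,
\begin{equation}\label{fM}
\varphi(M)_{ij}-\delta_{ij}\int\varphi\rho_{sc}\prec n^{-1/2}
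\end{equation}
simultaneously for all $\varphi$ that are analytic and bounded by a given constant in a fixed complex neighborhood of $[-2,2]$.

We also use the following facts on Gaussian variables, see \cite{Ja} for (i) and \cite{HP,BLNH} for (ii).

\begin{proposition}\label{p:gauss}
(i) Let $P$ be a polynomial of degree $q$ in a Gaussian vector with covariance $\Sigma$. Then $\mathbf{Var}\{P\}\le\|\Sigma\|\,\E\|\nabla P\|^2$ and $\|P\|_m\le m^{q/2}\|P\|_2$ for $m\ge2$. In particular,
\[
\Pb\{|P|>u\|P\|_2\}\le C\exp(-cu^{2/q}).
\]
(ii) Let $g^1,\dots,g^m$ be independent standard Gaussian vectors, and let $K_{e_1\dots e_m}$ be non-random matrices, all dimensions being at most $n^C$. For $J\subset\{1,\dots,m\}$ let $K_{[J]}$ be the block matrix with blocks $K_{e_1\dots e_m}$, block rows indexed by $(e_r)_{r\in J}$, and block columns indexed by $(e_r)_{r\notin J}$. Then
\[
\Big(\E\Big\|\sum g^1_{e_1}\cdots g^m_{e_m}K_{e_1\dots e_m}\Big\|^4\Big)^{1/4}\le C(\log n)^{m/2}\max_J\|K_{[J]}\|.
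\]
\end{proposition}

Part (ii) is the $m$-fold iteration of the non-commutative Khintchine inequality. Finally, we recall the differentiation formula of \cite{KKP,LP}. It is exact for polynomials of degree less than $Q$, and the remainder is bounded by Taylor's formula at zero.

\begin{proposition}\label{p:cum}
Let $\zeta$ have finite moments of all orders and cumulants $\kappa_l(\zeta)$, and let $g$ have $Q$ bounded derivatives. Then for any $L\ge1$ and $D>0$
\[
\Big|\E\{\zeta g(\zeta)\}-\sum_{l=0}^{Q-1}\frac{\kappa_{l+1}(\zeta)}{l!}\E\{g^{(l)}(\zeta)\}\Big|
\le C\sup_{|w|\le L}|g^{(Q)}(w)|+CL^{-D}\sup_{w}|g^{(Q)}(w)|,
\]
where $C$ depends on $Q$, $D$ and the moments of $\zeta$.
\end{proposition}

\section{The GOE case}\label{s:GOE}

Let $\partial_{ij}$ be the derivative in the direction $\Delta_{ij}$. Then for all $i,j$, including $i=j$,
\begin{equation}\label{ibp}
\E\{\widehat W_{ij}\,g(\widehat W)\}=\E\{\partial_{ij}g(\widehat W)\}.
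\end{equation}
For a tensor $T\in(\mathbb R^n)^{\otimes q}\otimes(\mathbb R^n)^{\otimes q}$ we put
\[
T(\partial)=\sum_{\mathbf i,\mathbf j}T_{\mathbf i\mathbf j}\,\partial_{i_1j_1}\cdots\partial_{i_qj_q},
\]
and we denote by $T^U_{\ba\bb}$ the components of $T$ in an orthonormal basis $U$. Given an observation of size $d$, a measurable function $\Phi:\mathcal X\to[-1,1]$ and a fixed $\tau>0$, define
\begin{equation}\label{f}
F(W)=\int\Phi(x)\rho(x|W)\pi(dx),\qquad f(B)=\E\{F(B+\sqrt\tau\,\widehat W)\}.
\end{equation}
The function $f$ is smooth, and its partial derivatives of any given order are bounded uniformly in $n$.

\begin{theorem}\label{t:GOE}
Let $d\ge n$, and let $B$ be any real symmetric matrix with an orthonormal eigenbasis $U$. Let $0\le h\le q$. Suppose that $T^U_{\ba\bb}=0$ whenever more than $2h$ values occur an odd number of times in $(a_1,\dots,a_q,b_1,\dots,b_q)$. Then
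\begin{equation}\label{key}
|T(\partial)f(B)|\le C(\log n)^{q/2}\,d^{h/2}\,n^{(q-h)/2}\max_{\ba,\bb}|T^U_{\ba\bb}|,
\end{equation}
where $C$ depends only on $q$ and $\tau$.
\end{theorem}

\begin{remark}
The hypothesis always holds with $h=q$. For a tensor with components of equal size, the bound given by the Schwarz inequality alone corresponds to $d=n^2$. Thus (\ref{key}) gains the factor $(d/n^2)^{1/2}$ for each derivative.
\end{remark}

\begin{proof}
Let $Z^1,\dots,Z^q$ be independent $n\times n$ matrices with i.i.d.\ standard Gaussian entries. Then $G^r=2^{-1/2}U(Z^r+Z^{rT})U^T$ are independent copies of $\widehat W$. Let $x$ be the outcome of the observation of $B+\sqrt{\tau/q}\sum_rG^r$. Applying (\ref{ibp}) once in each $G^r$, we get
\[
T(\partial)f(B)=(q/\tau)^{q/2}\,\E\Big\{\Phi(x)\sum_{\mathbf i,\mathbf j}T_{\mathbf i\mathbf j}\prod_{r=1}^qG^r_{i_rj_r}\Big\}.
\]
The inner sum is a linear combination of $2^q$ sums
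\[
X=\sum_{\ba,\bb}c_{\ba\bb}\prod_{r=1}^qZ^r_{a_rb_r},
\]
where $c$ is obtained from $T^U$ by interchanging some $a_r$ with $b_r$. We normalize so that $|c_{\ba\bb}|\le1$ and estimate $\|\E\{X|x\}\|_2$.

\textit{Step 1. Reduction to a graph.} For each $(\ba,\bb)$ split the $2q$ positions, by some fixed rule, into pairs carrying equal values and singletons carrying distinct values. The number of possible partitions is bounded, so we may assume that the partition is the same on the whole support of $c$. It has at most $2h$ singletons. Since $d\ge n$, the right-hand side of (\ref{key}) increases with $h$, and we may assume that there are exactly $2h$.

Consider the graph whose vertices are the blocks of the partition, and whose $r$th edge joins the blocks containing the positions of $a_r$ and $b_r$. It has $q$ edges and $q+h$ vertices. It is a disjoint union of cycles and of $h$ paths whose ends are the singletons. Choose one edge in each path, call the set of chosen edges $\mathcal E$, and let
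\[
\mathcal F=\sigma(x,\ Z^r:r\notin\mathcal E).
\]
By Jensen's inequality it suffices to estimate $\|\E\{X|\mathcal F\}\|_2$.

\textit{Step 2. Sign symmetry.} Write $X=\sum_{\mathbf v}X_{\mathbf v}$, where $\mathbf v=(v_1,\dots,v_{2h})$ lists the distinct values at the singletons. Let $\varsigma$ be a diagonal matrix with entries $\pm1$. The rotation $O=U\varsigma U^T$ commutes with $B$. Hence the map $(Z^r,x)\mapsto(\varsigma Z^r\varsigma,Ox)$ preserves the joint law. It also preserves $\mathcal F$, and it multiplies $X_{\mathbf v}$ by $\prod_l\varsigma_{v_l}$. Therefore $\E\{X_{\mathbf v}|\mathcal F\}$ and $\E\{X_{\mathbf v'}|\mathcal F\}$ are orthogonal unless $\mathbf v'$ is a permutation of $\mathbf v$. This yields
\begin{equation}\label{Km}
\|\E\{X|\mathcal F\}\|_2^2\le(2q)!\sum_{\mathbf v}\|\E\{X_{\mathbf v}|\mathcal F\}\|_2^2=(2q)!\,\E\|K\mathsf m\|^2 .
\end{equation}
Here $\mathsf m=\E\{\bigotimes_{r\in\mathcal E}Z^r|\mathcal F\}$, and $K$ is the $\mathcal F$-measurable matrix defined by $(X_{\mathbf v})_{\mathbf v}=K\bigotimes_{r\in\mathcal E}Z^r$.

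\textit{Step 3. Bound for $\mathsf m$.} Let $\bar\rho$ be the conditional density of the outcome given $(Z^r)_{r\notin\mathcal E}$, evaluated at $x$, and put $L=\max(0,-\log\bar\rho)$. Since $\pi$ is a probability measure, $\Pb\{L>u\}\le e^{-u}$. By Bayes' formula, the conditional law of $(Z^r)_{r\in\mathcal E}$ given $\mathcal F$ has a density at most $e^{d+L}$ with respect to the Gaussian law. The norm of this density in the space dual to $L^{d+L}$ is thus at most $e$.

For a unit vector $\vartheta$, the polynomial $(\vartheta,\bigotimes_{r\in\mathcal E}Z^r)$ has degree $h$ and unit $L^2$ norm. H\"older's inequality and Proposition \ref{p:gauss} (i) give $(\vartheta,\mathsf m)\le e(d+L)^{h/2}$. Hence
\begin{equation}\label{m}
(\E\|\mathsf m\|^4)^{1/4}\le Cd^{h/2}.
\end{equation}

\textit{Step 4. Bound for $K$.} The matrix $K$ is multilinear in $(Z^r)_{r\notin\mathcal E}$, so Proposition \ref{p:gauss} (ii) applies. Let $J$ be a set of edges disjoint from $\mathcal E$. The entries of $K_{[J]}$ are bounded by $1$. A row index of $K_{[J]}$ prescribes the values at the singletons and at the ends of the edges in $J$. A column index prescribes the values at the ends of the other edges.

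Each vertex is prescribed by the row, by the column, or by both. Let $\alpha$ vertices be prescribed only by the row and $\beta$ only by the column. Then a row has at most $n^\beta$ non-zero entries and a column at most $n^\alpha$, so $\|K_{[J]}\|^2\le n^{\alpha+\beta}$.

Every path contains an edge outside $J$. The two ends of a maximal segment of such edges are prescribed by both the row and the column. Thus $\alpha+\beta\le(q+h)-2h=q-h$, and
\[
(\E\|K\|^4)^{1/4}\le C(\log n)^{q/2}n^{(q-h)/2}.
\]
Together with (\ref{Km}) and (\ref{m}) this proves the theorem.
\end{proof}

The following tensors of order $q$ arise in the interpolation:
\begin{equation}\label{sigma}
\sigma_q=\sum_{i=1}^ne_i^{\otimes q},\qquad
(\bar\sigma_q)_{\ba}=n^{1-q/2}\sum_{\text{pairings of }\{1,\dots,q\}}\ \prod_{\text{pairs }\{r,r'\}}\delta_{a_ra_{r'}} .
\end{equation}
The tensor $\bar\sigma_q$ has the same components in all orthonormal bases, and it vanishes for odd $q$. Hence the operator
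\[
\mathcal D=(\bar\sigma_4\otimes\bar\sigma_4)(\partial)
\]
commutes with the conjugations $W\mapsto RWR^T$. It will be the only term that Theorem \ref{t:GOE} does not make small, and we need a bound for its powers.

\begin{lemma}\label{l:D}
For $l\ge1$ there are polynomials $X_l$ such that $\E\{(\mathcal D^lg)(\widehat W)\}=\E\{X_l(\widehat W)g(\widehat W)\}$ for all smooth $g$ with bounded derivatives, and
\[
\limsup_{n\to\infty}\|X_l(\widehat W)\|_2\le(Cl)^l,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Replacing $\partial_{ij}$ by $\widehat W_{ij}$ in $\mathcal D$ gives $3(\Tr\widehat M^2)^2+6\Tr\widehat M^4$. By (\ref{ibp}), $X_l$ is the Wick ordered $l$th power of this polynomial. Equivalently, it is the orthogonal projection onto the Wiener chaos of order $4l$ of $(3\zeta_2^2+6\zeta_4)^l$, where $\zeta_q=\Tr\widehat M^q-\E\Tr\widehat M^q$. Thus $\|X_l\|_2\le\|3\zeta_2^2+6\zeta_4\|_{2l}^l$. Each $\zeta_q$ converges to a Gaussian variable together with all moments \cite[Section 2.1.7]{AGZ}, and the bound follows.
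\end{proof}

\section{Equivariant observations in the Wigner case}\label{s:obs}

\begin{theorem}\label{t:obs}
Let $W$ be a non-Gaussian, Gaussian divisible Wigner matrix, let $p$ be defined by (\ref{p}), and fix $\eps>0$. Let $x$ be the outcome of an observation of $W$ of size
\[
d\le n^{2-2/p-\eps},
\]
and let $R$ be an independent Haar orthogonal matrix. Then $d_{TV}(\mathcal L(x),\mathcal L(Rx))\to0$ as $n\to\infty$, uniformly over all such observations.
\end{theorem}

\begin{corollary}\label{c:xi}
Let $W$ be as above, let $N\le n^{2-2/p-\eps}$, and fix $D>0$. Take arbitrary Borel functions $\varphi_l$ and non-random matrices $A_l$, $l=1,\dots,N$. For $R\in O(n)$ let $\nu_R$ be the joint law of the statistics $\xi^{RA_lR^T}[\varphi_l]$ of (\ref{xi}), each rounded by a fixed rule to one of at most $n^D$ values. Then
\[
\int d_{TV}\Big(\nu_R,\int\nu_{R'}\,dR'\Big)dR\to0 .
\]
\end{corollary}

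\begin{proof}
Observe a Haar matrix $R$ together with the rounded statistics, and let $O(n)$ act on $R$ by left multiplication. This is an observation of size $DN\log n$.
\end{proof}

\begin{remark}
The law $\int\nu_{R'}dR'$ corresponds to the matrix with the eigenvalues of $M$ and independent Haar eigenvectors. The corollary covers, for instance, all bilinear forms $(\varphi(M)\eta_a,\eta_b)$ on a typical orthonormal system of at most $n^{1-1/p-\eps}$ vectors. No regularity of $\varphi$ is needed.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t:obs}]
Decreasing $\eps$ and increasing $d$, we may assume that $d\ge n$. Put $\theta=d/n^2$, so that
\begin{equation}\label{theta}
n\theta^{q/2}\le n^{-\eps},\qquad q\ge p .
\end{equation}
It suffices to prove that $\E\{\Phi(x)\}\to0$ for any sequence of observations and any functions $\Phi:\mathcal X\to[-1,1]$ with $\int\Phi(Rx)dR\equiv0$. Define $F$ and $f$ by (\ref{f}) with $\tau=t/2$. By equivariance,
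\begin{equation}\label{zero}
\int F(RWR^T)dR=0\quad\text{for all }W.
\end{equation}

\textit{Step 1. Interpolation.} Let $\widehat W^0,\widehat W^1$ be independent copies of $\widehat W$, independent of $W'$. For $s\in[0,1]$ and $l\ge0$ put
\begin{gather*}
H_s=\sqrt{1-t}\,(\sqrt s\,W'+\sqrt{1-s}\,\widehat W^1),\qquad B_s=H_s+\sqrt\tau\,\widehat W^0,\\
f_l(H)=\E\{(\mathcal D^lf)(H+\sqrt\tau\,\widehat W^0)\},\qquad\phi_l(s)=\E\{f_l(H_s)\}.
\end{gather*}
Then $\phi_0(1)=\E\{\Phi(x)\}$. The matrix $H_0$ is a multiple of the GOE, and both $\mathcal D$ and the Gaussian convolution commute with conjugations. Hence (\ref{zero}) gives
\begin{equation}\label{init}
\phi_l(0)=0,\qquad l\ge0 .
\end{equation}
By Lemma \ref{l:D}, with $X_0=1$,
\begin{equation}\label{fl}
f_l(H)=\tau^{-2l}\,\E\{X_l(\widehat W^0)f(H+\sqrt\tau\,\widehat W^0)\}.
\end{equation}
Therefore, for any tensor $T$ and fixed $l$,
\begin{equation}\label{CS}
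|\phi_l(s)|\le\tau^{-2l}\|X_l\|_2,\qquad|\E\{T(\partial)f_l(H_s)\}|\le C\|T(\partial)f(B_s)\|_2 .
\end{equation}

Now differentiate $\phi_l$ in $s$. We apply Proposition \ref{p:cum} with $Q=2p$ and $L=n^{1/4}$ to each entry of $W'$, and (\ref{ibp}) to each entry of $\widehat W^1$. The second order terms cancel. The cumulants of order $q\ge3$ of $\sqrt{1-t}\,w'_{ij}$ equal $\kappa_q$, so
\begin{equation}\label{der}
\phi_l'(s)=\sum_{q=p}^{2p}\frac{\kappa_qs^{q/2-1}}{2(q-1)!}\,\E\{L_qf_l(H_s)\}+r_l(s),
\end{equation}
where $r_l$ is the sum of the remainders and
\[
L_q=\sum_{i<j}\partial_{ij}^q+2^{-q/2}\sum_i\partial_{ii}^q
=\tfrac12(\sigma_q\otimes\sigma_q)(\partial)+(2^{-q/2}-\tfrac12)\,\sigma_{2q}(\partial).
\]

\textit{Step 2. Estimates.} The matrix $(1-\tau)^{-1/2}B_s$ is a Gaussian divisible Wigner matrix, with the parameter $\tau/(1-\tau)$ and with moments bounded uniformly in $s$. So (\ref{deloc}) and Lemma \ref{l:aux} apply to its eigenbasis $U$. All quantities below are bounded by a power of $n$. Hence a bound with $\prec$ gives the same bound in $L^2$, up to an arbitrarily small power of $n$.

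Take $T=e_i^{\otimes q}\otimes e_j^{\otimes q}$. By (\ref{deloc}) and Theorem \ref{t:GOE} with $h=q$,
\[
\sup_{|w|\le n^{1/3}/2}|\partial_{ij}^qf(B_s+w\Delta_{ij})|\prec n^{-q}d^{q/2}=\theta^{q/2},
\]
where we decrease the range of $w$ by a constant factor if needed to account for the normalization. Using this with $q=2p+1$ together with (\ref{fl}) and (\ref{theta}), we obtain
\[
|r_l(s)|\le Cn^{2+\eps}\theta^{p+1/2}+o(1)=o(1).
\]
Similarly, $\max|\sigma_{2q}^U|\prec n^{1-q}$ by (\ref{deloc}), and so $\sigma_{2q}(\partial)f(B_s)\prec n\theta^{q/2}$.

It remains to consider $\sigma_q\otimes\sigma_q$. Write $\sigma_q=\bar\sigma_q+\sigma_q^\circ$. By Lemma \ref{l:aux} (i),
\[
\max|(\sigma_q^\circ)^U|\prec n^{(1-q)/2}.
\]
We apply Theorem \ref{t:GOE} with $h=q$, $h=q/2$ and $h=0$, respectively. The last two cases occur only for even $q$, since every value occurs an even number of times in a non-zero component of $\bar\sigma_q$. We get
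\begin{align*}
(\sigma_q^\circ\otimes\sigma_q^\circ)(\partial)f(B_s)&\prec n^{1-q}d^{q/2}=n\theta^{q/2},\\
(\bar\sigma_q\otimes\sigma_q^\circ)(\partial)f(B_s)&\prec n^{3/2-q}(dn)^{q/4}=n^{1-q/4}(n\theta^{q/2})^{1/2},\\
(\bar\sigma_q\otimes\bar\sigma_q)(\partial)f(B_s)&\prec n^{2-q/2}.
\end{align*}
The second bound also holds for $\sigma_q^\circ\otimes\bar\sigma_q$. By (\ref{theta}), all these bounds are negative powers of $n$, except the last one for $q=4$. That term is the operator $\mathcal D$. Hence (\ref{CS}) and (\ref{der}) yield, for every fixed $l$ and uniformly in $s$,
\begin{equation}\label{hier}
\phi_l'(s)=\frac{\kappa_4s}{24}\,\phi_{l+1}(s)+o(1).
\end{equation}

\textit{Step 3. Solution of the hierarchy.} By (\ref{CS}) and (\ref{hier}), each sequence $\phi_l$ is bounded and equicontinuous. Take any subsequence along which $\phi_l(\sqrt u)\to\psi_l(u)$ uniformly on $[0,1]$ for all $l$. By (\ref{init}), (\ref{hier}) and Lemma \ref{l:D},
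\[
\psi_l(u)=\frac{\kappa_4}{48}\int_0^u\psi_{l+1},\qquad\sup|\psi_l|\le(Cl)^l\quad(l\ge1).
\]
Thus $\psi_0$ is smooth and $|\psi_0^{(l)}|\le C^ll!$ on $[0,1]$, so $\psi_0$ is real analytic there. It vanishes at $0$ together with all its derivatives. Hence $\psi_0\equiv0$, and $\phi_0(1)\to0$.
\end{proof}

\section{Limiting probability law for the eigenvectors}\label{s:main}

\begin{theorem}\label{t:main}
Let $W$ be a non-Gaussian, Gaussian divisible Wigner matrix (\ref{W}) -- (\ref{div}), let $p$ be defined by (\ref{p}), and fix $\eps>0$.

(i) If $k\le n^{1-2/p-\eps}$, then
\[
\lim_{n\to\infty}\ \max_{|S|=k}\ d_{TV}\big(\mathcal L(\Lambda,U_S),\ \mathcal L(\Lambda)\otimes\pi_k\big)=0 .
\]

(ii) If $n^{1-2/p+\eps}\le k\le n$, then
\[
\lim_{n\to\infty}\ \binom nk^{-1}\sum_{|S|=k}d_{TV}\big(\mathcal L(U_S),\ \pi_k\big)=1 .
\]
\end{theorem}

\begin{remark}
Let $\varphi=\varphi_n$ be any Borel function supported in a bulk interval of length $n^{-2/p-\eps}$. By rigidity, with probability tending to one $\varphi(M)$ is a function of $(\Lambda,U_S)$ for a non-random set $S$ covered by (i). Hence the statistics $\xi^A[\varphi]$, jointly for \emph{all} matrices $A$, have asymptotically the same law as for Haar eigenvectors. The non-Gaussian effects found in \cite{Ly} for fixed $\varphi$ are thus absent on these scales.
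\end{remark}

\begin{proof}[Proof of (i)]
Let $C_0$ be the constant of Lemma \ref{l:aux} (iii), and put $\delta=n^{-C_0-4}$. We observe $(\Lambda,U_S)$ with a small error. Namely, clip each eigenvalue to $[-3,3]$ and add to it an independent uniform variable on $[-\delta,\delta]$. Call the result $\widetilde\Lambda$. Let $\widetilde U_S$ be distributed according to $\pi_k$ conditioned on $\{V:\|V-U_S\|_{HS}\le\delta\}$.

The manifold $\mathbb V_k$ is covered by $(3\sqrt k/\delta)^{nk}$ such balls, all of equal measure. Take as $\pi$ the product of the uniform measure on $[-4,4]^n$ and $\pi_k$, and put $\rho=1$ on the null set of matrices with a multiple eigenvalue. Then $(\widetilde\Lambda,\widetilde U_S)$ is the outcome of an observation of size $Cnk\log n$. By Theorem \ref{t:obs}, its law is at distance $o(1)$ from $\mathcal L(\widetilde\Lambda)\otimes\pi_k$.

It remains to show that $\mathcal L(\widetilde\Lambda,\widetilde U_S)$ is at distance $o(1)$ from $\mathcal L(\Lambda,U_S)$. Condition on $H=\sqrt{1-t}\,n^{-1/2}W'$ and assume that $\|H\|\le3$. The density of $(\Lambda,U)$ with respect to the Lebesgue and Haar measures is proportional to
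\begin{equation}\label{weyl}
\prod_{a<b}(\lambda_b-\lambda_a)\,\exp\Big(-\frac n{4t}\|U\Lambda U^T-H\|_{HS}^2\Big),
\end{equation}
where $\Lambda$ is viewed as a diagonal matrix. Call $\Lambda$ good if $\max|\lambda_a|\le5/2$ and all gaps are at least $n^{-C_0}$. This has probability $1-o(1)$.

If $V,V'\in\mathbb V_k$ and $\|V-V'\|_{HS}\le\delta$, then $V'=RV$ for some $R\in O(n)$ with $\|R-I\|\le C\delta$. One can take the orthogonal factor in the polar decomposition of $V'V^T+(I-V'V'^T)(I-VV^T)$. For good $\Lambda$, replacing $U$ by $RU$ and moving each $\lambda_a$ by at most $\delta$ multiplies (\ref{weyl}) by $1+o(1)$.

Hence the density of $(\Lambda,U_S)$ is constant, up to a factor $1+o(1)$, on the $\delta$-neighborhood of any point with good $\Lambda$. Our smoothing kernel is symmetric, so at such a point the density of $(\widetilde\Lambda,\widetilde U_S)$ is at least $1-o(1)$ times that of $(\Lambda,U_S)$. This proves (i).
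\end{proof}

\begin{proof}[Proof of (ii)]
Put $\beta=k/(2pn)$. Let $S_1,\dots,S_p$ be independent random sets, independent of $W$, each containing every index independently with probability $\beta$. Consider
\[
\mathcal T=\sum_{i,j=1}^n\ \prod_{r=1}^p\ \sum_{a\in S_r}\gamma_au_a(i)u_a(j).
\]
We will prove that for every Gaussian divisible Wigner matrix, including the GOE,
\begin{equation}\label{est}
\beta^{-p}n^{p/2-2}\,\mathcal T\to\mu_p\quad\text{in probability}.
\end{equation}

This implies (ii). Indeed, $|\bigcup_rS_r|\le k$ with probability $1-o(1)$. On this event complete $\bigcup_rS_r$ at random to a set $S$ of size $k$, and otherwise choose $S$ uniformly. By symmetry, $S$ is uniformly distributed. With probability $1-o(1)$, $\mathcal T$ is a function of $U_S$ and of the sets $S,S_1,\dots,S_p$. For the GOE the law of $U_S$ is $\pi_k$. Finally, $\mu_p$ differs from the Gaussian moment by $\kappa_p\ne0$. So (\ref{est}) gives a test that distinguishes the two laws with an error tending to zero on average over $S$.

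Denote by $\circ$ the entrywise product of vectors or matrices, and put $\Gamma=\sum_a\gamma_au_au_a^T$. By rigidity, $\|\Gamma-M\|_{HS}\prec n^{-1/2}$. Since $M_{ij}\prec n^{-1/2}$, we have for fixed $m$
\begin{equation}\label{GM}
\|\Gamma^{\circ m}-M^{\circ m}\|_{HS}\prec n^{-m/2}.
\end{equation}
This and the law of large numbers give
\[
\E\{\mathcal T|W\}=\beta^p\sum_{i,j}\Gamma_{ij}^p=\beta^pn^{2-p/2}(\mu_p+o(1))
\]
in probability. Next, write the indicators of the sets $S_r$ as $\beta$ plus centered variables and expand $\mathcal T$. The resulting terms are orthogonal, and
\begin{equation}\label{var}
\frac{\mathbf{Var}\{\mathcal T|W\}}{\beta^{2p}n^{4-p}}\le C\sum_{\ell=1}^p\beta^{-\ell}n^{p-4}\sum_{\bc\in\{1,\dots,n\}^\ell}Y_{\bc}^2,
\end{equation}
where
\[
Y_{\bc}=(\Gamma^{\circ m}u_{\bc},u_{\bc}),\qquad u_{\bc}=u_{c_1}\circ\dots\circ u_{c_\ell},\qquad m=p-\ell .
\]

By (\ref{deloc}), $\|u_{\bc}\|^2\prec n^{1-\ell}$. So by (\ref{GM}), replacing $\Gamma$ by $M$ changes $Y_{\bc}$ by at most $n^{1-\ell-m/2}$ in the sense of $\prec$. The matrix $W^{\circ m}-\mu_m\mathbf 1\mathbf 1^T$ has centered i.i.d.\ entries above the diagonal, and its norm is $\prec n^{1/2}$. Using Lemma \ref{l:aux} (i) for $(\mathbf 1,u_{\bc})$, we obtain for all $\bc$
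\begin{equation}\label{Y1}
Y_{\bc}\prec n^{-m/2}\big(n^{3/2-\ell}+|\mu_m|(\bar\sigma_\ell)_{\bc}^2\big).
\end{equation}

If $\ell\ge2$ and the indices $c_r$ are distinct, there is a better bound. Split the Gaussian part of $W$ into $p$ independent equal parts and expand $W^{\circ m}$. Since $m<p$, each of the resulting matrices does not involve at least one of these parts. Apply Lemma \ref{l:aux} (ii) with that part as the Gaussian component. This gives
\begin{equation}\label{Y2}
Y_{\bc}\prec n^{1-\ell-m/2}.
\end{equation}

For $\ell=1$, (\ref{Y1}) shows that the term of (\ref{var}) is $\prec(\beta n)^{-1}$. Let $\ell\ge2$. There are $O(n^{\ell-1})$ tuples with a repeated index, and $O(n^{\ell/2})$ tuples with $(\bar\sigma_\ell)_{\bc}\ne0$. By (\ref{Y1}) and (\ref{Y2}), the $\ell$th term of (\ref{var}) is
\[
\prec\beta^{-\ell}n^{-2}+\mathbf 1_{\{\ell\text{ even}\}}\,\mu_{p-\ell}^2\,(\beta\sqrt n)^{-\ell}.
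\]
Recall that $\beta\ge cn^{-2/p+\eps}$. The first summand is thus $O(n^{-\eps})$, and so is the second if $p\ge4$. If $p=3$, the second summand vanishes, because $\mu_1=0$. Hence (\ref{var}) tends to zero in probability, which proves (\ref{est}).
\end{proof}

\section{Auxiliary results}\label{s:aux}

\begin{lemma}\label{l:aux}
Let $M=H+\sqrt t\,\widehat M$ be Gaussian divisible, where $H=\sqrt{1-t}\,M'$ and $M'=n^{-1/2}W'$. Then the following statements hold.

(i) For every fixed $q\ge1$ and all indices $a_1,\dots,a_q$,
\[
\sum_{i=1}^nu_{a_1}(i)\cdots u_{a_q}(i)-(\bar\sigma_q)_{\ba}\prec n^{(1-q)/2}.
\]

(ii) Let $N$ be a random symmetric matrix such that $N_{ij}\prec1$ and $(N,H)$ is independent of $\widehat M$. Then for fixed $\ell\ge2$, distinct $c_1,\dots,c_\ell$ and $u_{\bc}=u_{c_1}\circ\dots\circ u_{c_\ell}$,
\[
(Nu_{\bc},u_{\bc})\prec n^{1-\ell}.
\]

(iii) There is $C_0>0$ such that $\min_a(\lambda_{a+1}-\lambda_a)\ge n^{-C_0}$ with probability $1-o(1)$.
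\end{lemma}

\begin{proof}
We show that a fixed number $\ell$ of eigenvectors can be compared, at a subexponential cost, with independent Gaussian vectors. We condition on $H$, and on $N$ in the case (ii), and assume that $\|H\|\le3$. In this proof $\Lambda$ denotes an $\ell\times\ell$ diagonal matrix with entries $\lambda_1,\dots,\lambda_\ell$, which are variables of integration.

\textit{Step 1. The intensity of eigenpairs.} For $V=(v_1,\dots,v_\ell)\in\mathbb V_\ell$ choose measurably a complementary frame $V_\perp$. Consider the change of variables
\[
M=V\Lambda V^T+V_\perp M_\perp V_\perp^T .
\]
It covers almost every $M$ once for each ordered $\ell$-tuple of distinct signed eigenvectors. By the Weyl integration formula, its Jacobian is proportional to $|P_{M_\perp}(\Lambda)|$, where
\[
P_{M_\perp}(\Lambda)=\prod_{a<b}(\lambda_b-\lambda_a)\prod_{a=1}^\ell\det(M_\perp-\lambda_a).
\]
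Moreover,
\[
\|M-H\|_{HS}^2=2\|HV-V\Lambda\|_{HS}^2-\|V^THV-\Lambda\|_{HS}^2+\|M_\perp-V_\perp^THV_\perp\|_{HS}^2 .
\]
Hence the expected number of such tuples in $d\Lambda\,\pi_\ell(dV)$ has the density
\[
\mathcal R(\Lambda,V)=c_ne^{\mathcal H(\Lambda,V)}\Psi(\Lambda,V),\qquad
\Psi(\Lambda,V)=\E\big|P_{V_\perp^TMV_\perp}(\Lambda)\big|,
\]
where the expectation is over $\widehat M$, and
\[
\mathcal H(\Lambda,V)=-\frac n{2t}\|HV-V\Lambda\|_{HS}^2+\frac n{4t}\|V^THV-\Lambda\|_{HS}^2 .
\]
The total mass of $\mathcal R$ is at most $(2n)^\ell$. Let $\mathcal R_0$ and $\Psi_0$ be defined in the same way, with the indicator of $\|V_\perp^TMV_\perp\|\le3$ inserted in the expectation.

\textit{Step 2. Elimination of the determinants.} We claim that for $\|\Lambda\|\le3$
\begin{equation}\label{R0}
\mathcal R_0(\Lambda,V)\le n^C\,e^{\mathcal H(\Lambda,V)}\Big/\int e^{\mathcal H(\Lambda,V')}\pi_\ell(dV').
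\end{equation}
Let $M_1$ and $M_2$ be the compressions of the same matrix $M$ to the complements of $V$ and $V'$, and let $\|M_1\|\le3$. By interlacing, their eigenvalue counting functions differ by at most $\ell$. The function $x\mapsto\min\{\log|x-\lambda-in^{-4}|,\log7\}$ has total variation $O(\log n)$. Therefore, for $|\lambda|\le3$,
\[
|\det(M_1-\lambda)|\le n^C|\det(M_2-\lambda-in^{-4})|.
\]
A common shift does not change the Vandermonde factor, so $|P_{M_1}(\Lambda)|\le n^C|P_{M_2}(\Lambda+in^{-4})|$.

Let $P$ be a polynomial of degree at most $n$, and let $I=[\lambda-n^{-2},\lambda+n^{-2}]$. Markov's inequality $\sup_I|P'|\le n^4\sup_I|P|$ implies
\[
|P(\lambda+in^{-4})|\le e\sup_I|P|\le Cn^4\int_I|P|.
\]
Applying this in each variable and taking the expectation, we get for all $V,V'$
\[
\Psi_0(\Lambda,V)\le n^C\int_{\|\Lambda'-\Lambda\|\le n^{-2}}\Psi(\Lambda',V')\,d\Lambda' .
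\]
Multiply this by $c_ne^{\mathcal H(\Lambda,V')}$ and integrate over $V'$. Since $\mathcal H(\Lambda,V')\le\mathcal H(\Lambda',V')+C$, the right-hand side becomes at most $n^C$ times the total mass of $\mathcal R$. This proves (\ref{R0}).

For $\ell=2$, (\ref{R0}) shows that on the event $\|M\|\le3$ the intensity of pairs of eigenvalues is at most $n^C$. This gives (iii).

\textit{Step 3. The Gaussian vectors.} Put $r=\sqrt{1-t}$ and
\[
g_\lambda(x)=\frac t{(rx-\lambda)^2+t\lambda(rx-\lambda)+t^2},\qquad\Sigma_\lambda=g_\lambda(M').
\]
For $x=2\cos\alpha$ and $\lambda=2\cos\alpha'$ the denominator equals
\[
|1-re^{i(\alpha+\alpha')}|^2\,|1-re^{i(\alpha-\alpha')}|^2\ge(1-r)^4,
\]
and $g_\lambda(x)=\sum_{j\ge0}r^j\,\mathsf U_j(x/2)\,\mathsf U_j(\lambda/2)$ is the Poisson kernel of the Chebyshev polynomials of the second kind. In particular, $\int g_\lambda\rho_{sc}=1$.

By compactness and analyticity, there is $c_0>0$ such that for $|\lambda|\le2+c_0$ this identity persists, and $g_\lambda$ is analytic and uniformly bounded in a fixed complex neighborhood of $[-2,2]$. In view of (\ref{fM}), for any fixed $\eps>0$ we may assume that
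\begin{equation}\label{Sig}
c\le\Sigma_\lambda\le C,\qquad|(\Sigma_\lambda)_{ij}-\delta_{ij}|\le n^{-1/2+\eps/2},\qquad|\lambda|\le2+c_0,
\end{equation}
since this fails with probability less than any power of $n^{-1}$.

For $\|\Lambda\|\le2+c_0$ and an $n\times\ell$ matrix $Y=(y_1,\dots,y_\ell)$ put
\[
\mathcal Q(Y)=\frac n2\sum_{a=1}^\ell\big((\Sigma_{\lambda_a}^{-1}-I)y_a,y_a\big).
\]
Writing $V^THV-\Lambda=\mathsf e-t\Lambda$ and expanding the square, we find that on $\mathbb V_\ell$
\begin{equation}\label{HQ}
\mathcal H(\Lambda,V)=-\mathcal Q(V)+\frac n{4t}\|\mathsf e\|_{HS}^2+\mathrm{const}(\Lambda),\qquad\mathsf e=V^THV-(1-t)\Lambda .
\end{equation}
By (\ref{equi}) and rigidity, up to an event of negligible probability all the eigenpairs satisfy $\|\mathsf e\|_{HS}\le n^{-1/2+\eps}$ and $\|\Lambda\|\le2+c_0$. On this set (\ref{R0}) and (\ref{HQ}) give
\begin{equation}\label{RQ}
\mathcal R_0(\Lambda,V)\le e^{Cn^{2\eps}}e^{-\mathcal Q(V)}\Big/\int e^{-\mathcal Q}d\pi_\ell .
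\end{equation}

Let $\Pb_0$ be the law of $Y$ with i.i.d.\ $\mathcal N(0,1/n)$ entries. Then $e^{-\mathcal Q}\Pb_0=Z\,\Pb_\Lambda$, where $Z$ is a constant and under $\Pb_\Lambda$ the vectors $y_a$ are independent with the laws $\mathcal N(0,\Sigma_{\lambda_a}/n)$. Under $\Pb_0$ the frame $V(Y)=Y(Y^TY)^{-1/2}$ is Haar distributed and independent of $Y^TY$.

By (\ref{Sig}) and Chebyshev's inequality, with $\Pb_\Lambda$-probability at least $1/2$ we have, for all $a,b$,
\[
|(y_a,y_b)-\delta_{ab}|\le n^{-1/2+\eps},\qquad\big|\big((\Sigma_{\lambda_a}^{-1}-I)y_a,y_b\big)\big|\le n^{-1/2+\eps}.
\]
On this event $|\mathcal Q(V(Y))-\mathcal Q(Y)|\le Cn^{2\eps}$. Hence
\begin{equation}\label{low}
\int e^{-\mathcal Q}d\pi_\ell=\E_0\{e^{-\mathcal Q(V(Y))}\}\ge Ze^{-Cn^{2\eps}}.
\end{equation}

On the other hand, fix $D\ge1$. By the explicit form of the Wishart density, the event $\|Y^TY-I\|\le n^{-D}$ has $\Pb_0$-probability at least $n^{-C}$. On it $\|V(Y)-Y\|\le Cn^{-D}$ and $|\mathcal Q(V(Y))-\mathcal Q(Y)|\le C$. Therefore, for any Borel set $\mathcal B\subset\mathbb V_\ell$,
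\begin{equation}\label{up}
\int_{\mathcal B}e^{-\mathcal Q}d\pi_\ell\le n^CZ\,\Pb_\Lambda\{\mathrm{dist}(Y,\mathcal B)\le Cn^{-D}\}.
\end{equation}

Now let $P(Y)$ be a polynomial of bounded degree, whose coefficients are $\prec1$ and are fixed by the conditioning. Suppose that for some fixed $\alpha$
\begin{equation}\label{L2}
\sup_{\|\Lambda\|\le2+c_0}\|P\|_{L^2(\Pb_\Lambda)}\prec n^{-\alpha}.
\end{equation}
Fix $\eps_1>0$ and take $\mathcal B=\{|P|>n^{\eps_1-\alpha}\}$. Near $\mathbb V_\ell$ the Lipschitz constant of $P$ is at most $n^C$. So for large $D$, by Proposition \ref{p:gauss} (i), the probability in (\ref{up}) is at most $\exp(-n^{c\eps_1})$. Choose $\eps$ with $3\eps<c\eps_1$ and integrate (\ref{RQ}) over $\mathcal B$ and $\Lambda$, using (\ref{low}) and (\ref{up}). We conclude that (\ref{L2}) implies
\begin{equation}\label{transfer}
P(u_{c_1},\dots,u_{c_\ell})\prec n^{-\alpha}\qquad\text{for all distinct }c_1,\dots,c_\ell .
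\end{equation}

\textit{Step 4. Proof of (i) and (ii).} For (i), let $m_1,\dots,m_\ell$ be the multiplicities of the distinct values in $\ba$, and put
\[
P(Y)=\sum_i\prod_{b=1}^\ell y_b(i)^{m_b}-(\bar\sigma_q)_{\ba}.
\]
If some $m_b$ is odd, then $(\bar\sigma_q)_{\ba}=0$ and $\E_\Lambda P=0$. Otherwise $(\bar\sigma_q)_{\ba}=n^{1-q/2}\prod_b(m_b-1)!!$, and (\ref{Sig}) gives $\E_\Lambda P\prec n^{1-q/2}n^{-1/2}$. By the Poincar\'e inequality,
\[
\mathbf{Var}_\Lambda\{P\}\le Cn^{-1}\cdot n\cdot n^{1-q}.
\]
So (\ref{L2}) holds with $\alpha=(q-1)/2$, and (\ref{transfer}) gives (i).

For (ii), put $y=y_1\circ\dots\circ y_\ell$ and $P(Y)=(Ny,y)$. The covariance matrix of $y$ is $n^{-\ell}\Sigma_{\lambda_1}\circ\dots\circ\Sigma_{\lambda_\ell}$, and its norm is at most $Cn^{-\ell}$. By (\ref{Sig}) and since $\ell\ge2$,
\[
\E_\Lambda P\prec n^{-\ell}(n+n^{2-\ell/2})\le2n^{1-\ell},\qquad\E_\Lambda\{(Ny)(i)^2\}\prec n^{1-\ell}.
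\]
The derivative of $P$ in $y_a(i)$ is $2(Ny)(i)\prod_{b\ne a}y_b(i)$. By the Schwarz inequality and Proposition \ref{p:gauss} (i), its second moment is $\prec n^{2-2\ell}$. The Poincar\'e inequality then gives $\mathbf{Var}_\Lambda\{P\}\prec n^{2-2\ell}$. So (\ref{L2}) holds with $\alpha=\ell-1$, and (\ref{transfer}) gives (ii).
\end{proof}

\end{document}
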